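\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{property}[theorem]{Property}
\newtheorem{example}[theorem]{Example}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Step}{\mathrm{Step}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}

\title{The Deterministic Competitive Ratio of\\ the Online $k$-Taxi Problem Is $\Theta(2^k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the online $k$-taxi problem, passengers appear one at a time in a metric space, and each must be driven from a pickup point to a destination by one of $k$ taxis. Only empty driving is charged.

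Coester, Huang and Poon recently obtained the first competitive ratios that depend on $k$ alone: $9^{k-1}$ for a randomized algorithm against adaptive online adversaries, and $81^{k-1}$ for a deterministic algorithm. The known lower bound in both settings is $\Omega(2^k)$. We give a deterministic $O(2^k)$-competitive algorithm for all metric spaces, which determines both ratios up to a constant factor.
\end{abstract}

\section{Introduction}

The online $k$-taxi problem~\cite{FRR90} is played with $k$ taxis in a metric space $(V,d)$. A request $(r,s)$ asks for some taxi to drive to $r$ and carry a passenger from there to $s$, and it must be served before the next request is revealed. We study the ``hard'' version, in which the ride from $r$ to $s$ is free and all other movement costs its length. Requests with $r=s$ give the $k$-server problem.

Coester and Koutsoupias~\cite[Theorem~1]{CK19} proved that no randomized algorithm has competitive ratio below $2^k-1$ against adaptive online adversaries, even on hierarchically separated trees (HSTs). They matched this bound on HSTs, and showed that the deterministic ratio for $k=2$ is $9$ on general metrics. Coester and Poon~\cite{CP26} obtained a finite ratio for $k=3$. For larger $k$, the bounds of~\cite{CK19,BBCS21,BCN23,GKP24} on general metrics grow with the number of points or the aspect ratio.

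Coester, Huang and Poon~\cite{CHP26} removed this dependence. Their algorithm, a version of Harmonic that ranks the taxis, is $9^{k-1}$-competitive against adaptive online adversaries, and they show that this is tight for it. Derandomization gives them a deterministic ratio of $81^{k-1}$. The base of the exponential was thus known to lie between $2$ and $9$ for randomized algorithms, and between $2$ and $81$ for deterministic ones.

\subsection{Our Results}

We show that the base is $2$, with no further factor depending on $k$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for every $k$ and every metric space, the online $k$-taxi problem has a deterministic $c\cdot2^k$-competitive algorithm.
\end{theorem}

A deterministic guarantee holds against every kind of adversary, so the lower bound of~\cite{CK19} gives the following.

\begin{corollary}
On general metrics, the competitive ratio of the $k$-taxi problem is $\Theta(2^k)$, both for deterministic algorithms and for randomized algorithms against adaptive online adversaries.
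\end{corollary}

Our constant $c$ is very large, and we have not optimized it. The first step of the proof is a simpler algorithm with an explicit bound.

\begin{theorem}\label{thm:basic}
For every $k$ and every metric space, the online $k$-taxi problem has a deterministic algorithm with competitive ratio
\[
(k+2)\Bigl(2+\frac2k\Bigr)^{k-1}-(k+1)\;<\;e(k+1)2^{k-1}.
\]
\end{theorem}

This is the optimal value $9$ for $k=2$, and it is smaller than $9^{k-1}$ for every $k\ge3$. For $k=3$ and $k=4$ it is about $31.6$ and $88.8$, while the deterministic lower bounds of Coester and Tudose~\cite{CT26} are about $29.9$ and $78.6$. We do not determine the exact ratio for $k\ge3$, nor the ratio against oblivious adversaries.

Both algorithms maintain a \emph{schedule}: a matching that assigns to every pickup so far the earlier drop-off, or initial position, from which its taxi came. The schedule may be revised at a cost equal to the length of the changed edges. The analysis compares it with an offline schedule, in which an edge is weighted by roughly $2^n$ if $n$ taxis are still needed at that time. The main step is an exchange along an alternating path, which saves one taxi and roughly doubles the length at worst. This proves Theorem~\ref{thm:basic}. To remove the factor $k$, we run an algorithm designed for $B$ taxis and restart it whenever its observed ratio is too large. The result handles $2B$ taxis, and the constant in front of the exponential grows by a factor of only $1+O(1/B)$.

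\subsection{Related Work}

Deterministic traversal of layered graphs of width $k$ reduces to $k$-taxi~\cite[Theorem~3]{CK19}. For that problem, the bound $O(9^k)$ of~\cite{FFKRRV98} was eventually lowered to $O(k2^k)$ by Burley~\cite{Bur96}, using the generalized work function algorithm, for which his analysis is tight. Coester and Tudose~\cite{CT26} recently reached $O(2^k)$, with switching thresholds that depend on the level in an evolving tree. Theorems~\ref{thm:basic} and~\ref{thm:main} extend these two bounds to $k$-taxi. The geometric weights in our potential are modeled on Burley's analysis (see also~\cite{Sit14}). The idea that higher levels need tighter thresholds is from~\cite{CT26}, although we implement it differently.

The update rule behind Theorem~\ref{thm:basic} is not new. It is the generalized work function rule with schedules as states, and it is essentially the net-cost rule of Raghvendra~\cite{Rag16} for online metric matching. Analyzing $k$-taxi backwards in time was introduced by Buchbinder, Coester and Naor~\cite{BCN23}, who construct a dual solution for Double Coverage on trees; Lalani~\cite{Lal26} gives potential function proofs of their bounds. We construct a primal solution backwards instead. A hierarchy of instances with fewer taxis is also central to~\cite{CHP26}, where the algorithm maintains it explicitly. For the $k$-server problem, the work function algorithm is now known to be $k$-competitive~\cite{CKZ26}, improving the bound $2k-1$ of~\cite{KP95}. Our upper bounds use none of these results.

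\section{Preliminaries}\label{sec:prelim}

Let $s_{1-k},\dots,s_0$ be the initial positions and $(r_1,s_1),\dots,(r_T,s_T)$ the requests. Write $\OPT$ for the optimal offline cost. All our bounds hold without an additive constant.

\paragraph{Schedules.}
Form a bipartite graph with a \emph{source} $v$ located at $s_v$ for $1-k\le v\le T$, and a \emph{pickup} $u$ located at $r_u$ for $1\le u\le T$. There is an edge $vu$ of length $d(vu)\coloneqq d(s_v,r_u)$ whenever $v<u$. The sources $v\le0$ and their edges are called \emph{initial}. For $0<\eta\le1$, let $d_\eta$ be the length function obtained by multiplying the lengths of initial edges by $\eta$. Thus $\eta d\le d_\eta\le d$. The length of an edge set is the sum of its edge lengths.

A \emph{$t$-schedule} is a matching that covers exactly the pickups $1,\dots,t$. It \emph{uses} $t$ sources, and the other $k$ sources $v\le t$ are \emph{free}. A schedule describes a way to serve the first $t$ requests that leaves the taxis at its free sources. By the triangle inequality, $\OPT$ is the minimum of $d(\sigma)$ over all $T$-schedules $\sigma$. We write $\sigma|_t$ for the restriction of $\sigma$ to the pickups $1,\dots,t$.

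Our algorithms output a $t$-schedule $\pi_t$ after request $t$, starting from $\pi_0=\varnothing$. We define their cost by $\ALG_t\coloneqq d(\pi_{t-1}\triangle\pi_t)$ and $\ALG\coloneqq\sum_t\ALG_t$. The next claim justifies this definition.

\begin{claim}
Taxis located at the free sources of $\pi_{t-1}$ can serve request $t$ and reach the free sources of $\pi_t$ at cost at most $d(\pi_{t-1}\triangle\pi_t)$.
\end{claim}
\begin{proof}
Every source used only by $\pi_t$ starts a path in $\pi_{t-1}\triangle\pi_t$. This path ends at pickup $t$ or at a source used only by $\pi_{t-1}$. The paths are disjoint, and by counting, every such endpoint is reached. Move a taxi from the start of each path to its end, and then carry the passenger to $s_t$.
\end{proof}

\paragraph{Links.}
Let $t<t'$, let $\pi$ be a $t$-schedule, and let $\sigma$ be a $t'$-schedule. An edge $vu\in\sigma$ is \emph{crossing} if $v\le t<u$. Its component in $\sigma\triangle\pi$ is an alternating path $P$ that starts at $u$ and ends, with an edge of $\sigma$, at a free source of $\pi$. All other pickups on $P$ are at most $t$. We call $P$ a \emph{link}. Different crossing edges have disjoint links. We use links in two ways.

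\emph{Shortcutting.} Keep only the edges of $\sigma$ with pickups after $t$, and replace each crossing edge by the edge joining the two ends of its link. This serves requests $t+1,\dots,t'$ from the free sources of $\pi$. Each new edge has $d$-length at most that of its link.

\emph{Exchanging.} Suppose that $p\le t+1$ and that the link $P$ contains a source smaller than $p$. Let $P_p$ be the part of $P$ from its start to the first such source $v$, and define
\[
\sigma_p\coloneqq(\sigma\triangle P_p)|_t .
\]
Since $P_p$ begins and ends with edges of $\sigma$, the set $\sigma_p$ is a $t$-schedule. It uses only sources used by $\sigma$, and it does not use $v$. Its edges outside $\sigma$ belong to $P\cap\pi$ and have pickups after $p$.

\begin{example}
Two taxis start at $0$ on the line, and the requests are $(0,1)$, $(0,-1)$, $(0,5)$, $(1,1)$. Writing $v\to u$ for an edge, let $\pi=\{-1\to1,\,1\to2,\,0\to3\}$ and $\sigma=\{-1\to1,\,0\to2,\,2\to3,\,1\to4\}$. Each has length $1$ and uses both taxis. The link visits pickup $4$, source $1$, pickup $2$, source $0$, pickup $3$ and source $2$. The exchange $\sigma_1=\{-1\to1,\,1\to2,\,2\to3\}$ has length $2$ and uses only one taxi.
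\end{example}

\section{Algorithm Description}

Let $\ell$ be a nonnegative length function and let $0<\mu<1$. For a schedule $\pi$, define
\[
\Step_{\ell,\mu}(\pi,t)\coloneqq\text{a $t$-schedule $\pi'$ minimizing }\ \ell(\pi')+\mu\,\ell(\pi\triangle\pi').
\]
This is a minimum-cost matching, with costs $(1-\mu)\ell$ on $\pi$ and $(1+\mu)\ell$ elsewhere. The \emph{basic algorithm} $\cW_\lambda$ sets $\pi_t\coloneqq\Step_{d,\lambda}(\pi_{t-1},t)$.

For Theorem~\ref{thm:main}, we define an algorithm $\cA_B$ for each $B\in\{2,4,8,\dots\}$. Each of them can be run with any number of taxis. The parameters are
\[
\eta_B\coloneqq\frac1{32B^3},\qquad E_2\coloneqq2^{20},\qquad E_{2B}\coloneqq\frac{E_B}{\eta_B^6},\qquad K_B\coloneqq(B+1)E_B .
\]
By induction,
\begin{equation}\label{eq:E}
E_B\ge16/\eta_B^2\qquad\text{and}\qquad \log E_B=O(\log^2B).
\end{equation}
Let $\cA_2\coloneqq\cW_{1/3}$. Algorithm~\ref{alg:main} constructs $\cA_{2B}$ from $\cA_B$. It keeps a schedule $\hat\pi$, called the \emph{anchor}, and lets a copy of $\cA_B$ extend it. The copy sees its own instance, whose initial sources are the free sources of the anchor and whose requests are those received since the copy was started.

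\begin{algorithm}[ht]
\caption{The algorithm $\cA_{2B}$}\label{alg:main}
\begin{algorithmic}
\State Let $\ell\gets d_{\eta_{2B}}$ and $\hat\pi\gets\varnothing$, and start a copy of $\cA_B$.
\For{$t=1,2,\dots$}
\State Pass request $t$ to the copy.
\State Let $\rho$ be its schedule, $A$ its total cost, and $\omega$ the optimal cost of its instance.
\If{$A\le K_B\,\omega$}
\State Output $\hat\pi\cup\rho$.
\Else
\State Set $\hat\pi\gets\Step_{\ell,\eta_B}(\hat\pi,t)$ and output $\hat\pi$.
\State Replace the copy by a new one, started at the free sources of $\hat\pi$.
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

Each request takes $O(\log B)$ minimum-cost matching computations. The following property of $\Step$ is used throughout the analysis of Algorithm~\ref{alg:main}.

\begin{claim}[Stability]\label{cl:stable}
Let $\pi$ be empty (with $t=0$) or a $t$-schedule produced by $\Step_{\ell,\mu}$, and let $\kappa=\frac{1+\mu}{1-\mu}$. Then $\ell(\pi)\le\kappa\,\ell(\pi')$ for every $t$-schedule $\pi'$. Moreover, every link $P$ between $\pi$ and a longer schedule $\sigma$ satisfies $\ell(P\cap\pi)\le\kappa\,\ell(P\cap\sigma|_t)$.
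\end{claim}
\begin{proof}
The empty case is trivial. If $\pi=\Step_{\ell,\mu}(\pi^-,t)$, then minimality and $\ell(\pi^-\triangle\pi')\le\ell(\pi^-\triangle\pi)+\ell(\pi\triangle\pi')$ give $\ell(\pi)\le\ell(\pi')+\mu\,\ell(\pi\triangle\pi')$. Equivalently, $\ell(\pi\setminus\pi')\le\kappa\,\ell(\pi'\setminus\pi)$. This implies the first statement. For the second, take $\pi'=\pi\triangle(P\setminus\{f\})$, where $f$ is the crossing edge of $P$.
\end{proof}

\section{The Analysis}

For a $t$-schedule $\sigma$ and $1\le u\le t$, define the \emph{load}
\begin{equation}\label{eq:load}
n_\sigma(u)\coloneqq\bigl|\{vu'\in\sigma\colon v<u\le u'\}\bigr|=\bigl|\{v<u\colon\sigma\text{ uses }v\}\bigr|-(u-1).
\end{equation}
It counts the taxis that serve at least one of the requests $u,\dots,t$, so
\[
k\ge n_\sigma(1)\ge\dots\ge n_\sigma(t)=1 .
\]
By~\eqref{eq:load}, neither restricting nor exchanging increases any load, and an exchange satisfies
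\begin{equation}\label{eq:drop}
n_{\sigma_p}(u)\le n_\sigma(u)-1\qquad(p\le u\le t).
\end{equation}
For a base $q\ge2$, a length function $\ell$ and a starting time $1\le\tau\le t$, our potential is
\[
\Phi^\tau_{q,\ell}(\sigma)\coloneqq\sum_{vu\in\sigma}q^{\,n_\sigma(\max\{u,\tau\})}\,\ell(vu).
\]
It will bound the online cost from request $\tau$ onwards.

\subsection{Setup}

We prove the following property of $\cA_B$ by induction on $B$.

\begin{property}[with constant $C$]\label{prop:main}
On every instance, with any number of taxis and any number $T$ of requests, $\cA_B$ satisfies:
\begin{enumerate}
\item[(a)] $d(\pi_T)\le E_B\,\OPT$.
\item[(b)] For every $1\le\tau\le T$ and every $T$-schedule $\sigma$ with $n_\sigma(\tau)\le B$,
\[
\sum_{t=\tau}^T\ALG_t\le C\,\Phi^\tau_{2,d_{\eta_B}}(\sigma)+E_B\,\OPT .
\]
\end{enumerate}
\end{property}

\begin{lemma}\label{lem:implication}
If Property~\ref{prop:main} holds for all $B$ with the same constant $C$, then Theorem~\ref{thm:main} holds.
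\end{lemma}
\begin{proof}
Choose $B\in\{2,4,\dots\}$ with $k\le B\le2k$, and apply (b) with $\tau=1$ and an optimal schedule. All loads are at most $k$, so $\ALG\le(C2^k+E_B)\OPT$. By~\eqref{eq:E}, $E_B=O(2^k)$.
\end{proof}

\subsection{Proof Idea}

We start from an offline schedule $\sigma$ and remove the requests from last to first. At each step we modify $\sigma$ so that the decrease in its potential pays for the algorithm.

\paragraph{A link with constant load.}
Let $\pi$ be the schedule of $\cW_\lambda$ before the last request, and let $P$ be the link of that request. Suppose that the load of $\sigma$ is constant over the earlier requests spanned by $P$. Exchanging up to the earliest source of $P$ lowers the load on this interval by one. By stability, it multiplies the length of $\sigma$ on the interval by at most $1+\frac{1+\lambda}{1-\lambda}=\frac2{1-\lambda}$. With this base, the potential does not increase. The slack in the stability inequality, together with the last edge of $\sigma$, pays for a $\lambda$ fraction of the online cost in the amortized sense. The resulting ratio is about $\frac1\lambda(\frac2{1-\lambda})^{k-1}$, which is $O(k2^k)$ for $\lambda\approx1/k$.

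\paragraph{Plan of the full proof.}
Section~\ref{sec:exchange} handles varying loads by choosing where to stop the exchange. Section~\ref{sec:restart} removes the factor $1/\lambda$. In Algorithm~\ref{alg:main}, the anchor moves only after the copy has paid far more than its optimum, so moving the anchor adds little to the total cost. However, the copy does not start where $\sigma$ has its taxis. Shortcutting repairs this at the price of long initial edges, which is why Property~\ref{prop:main} discounts such edges. The discount must become stronger as $B$ doubles, so links that reach an initial source need a separate counting argument.

\subsection{The Exchange Lemma and the Basic Algorithm}\label{sec:exchange}

\begin{lemma}\label{lem:exchange}
Let $0<\lambda<1$, $q=2/(1-\lambda)$, $1\le\tau\le t<t'$ and $\Phi=\Phi^\tau_{q,\ell}$. Let $P$ be a link between a $t$-schedule $\pi$ and a $t'$-schedule $\sigma$. Put $S=\sigma|_t$ if $P$ contains an initial source, and $S=P\cap\sigma|_t$ otherwise. Then there is a $t$-schedule $\sigma'$, with loads at most those of $\sigma$, such that
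\[
\Phi(\sigma)-\Phi(\sigma')\ge\sum_{vu\in\sigma,\,u>t}q^{n_\sigma(u)}\ell(vu)+\frac{q^{n_\sigma(t)}}2\max\bigl\{0,\,(1+\lambda)\ell(S)-(1-\lambda)\ell(P\cap\pi)\bigr\}.
\]
\end{lemma}
\begin{proof}
Call $\max\{u,\tau\}$ the \emph{time} of an edge $vu$. For $\tau\le u\le t$, let $x_u$ and $y_u$ be the total $\ell$-lengths of the edges of time $u$ in $\sigma|_t$ and in $P\cap\pi$, respectively. Put
\[
w_u=q^{n_\sigma(u)},\qquad z_u=(1+\lambda)x_u-(1-\lambda)y_u .
\]
Let $v_0$ be the smallest source on $P$, and let $p_0=\max\{\tau,v_0+1\}\le t+1$. Every edge of $P$ has time at least $p_0$. If $v_0$ is initial, then $p_0=\tau$, and the same holds for every edge of $\sigma|_t$. Hence
\begin{equation}\label{eq:z}
\sum_{u=p_0}^tz_u\ge(1+\lambda)\ell(S)-(1-\lambda)\ell(P\cap\pi).
\end{equation}

For $p_0\le p\le t+1$, the exchange $\sigma_p$ is defined, and~\eqref{eq:drop} gives
\[
\Phi(\sigma_p)\le\sum_{u=\tau}^{p-1}w_ux_u+\sum_{u=p}^t\frac{w_u}q(x_u+y_u).
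\]
Since $1/q=(1-\lambda)/2$ and $1-1/q=(1+\lambda)/2$, it follows that
\[
\Phi(\sigma)-\Phi(\sigma_p)\ge\sum_{vu\in\sigma,\,u>t}q^{n_\sigma(u)}\ell(vu)+G_p,\qquad\text{where }G_p\coloneqq\frac12\sum_{u=p}^tw_uz_u .
\]
Let $\sigma'=\sigma_p$ for the $p$ that maximizes $G_p$, and call the maximum $G$. Then $G\ge G_{t+1}=0$. If $p_0=t+1$, this and~\eqref{eq:z} prove the lemma. Otherwise, the weights $w_u$ are nonincreasing, so summation by parts gives
\[
\frac12\sum_{u=p_0}^tz_u=\sum_{u=p_0}^t\frac{G_u-G_{u+1}}{w_u}=\frac{G_{p_0}}{w_{p_0}}+\sum_{u=p_0+1}^tG_u\Bigl(\frac1{w_u}-\frac1{w_{u-1}}\Bigr)\le\frac G{w_t}.
\]
Combining this with~\eqref{eq:z} completes the proof.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $0<\lambda<1$ and $q=2/(1-\lambda)$. For every $1\le\tau\le T$ and every $T$-schedule $\sigma$, algorithm $\cW_\lambda$ satisfies
\[
d(\pi_T)-d(\pi_{\tau-1})+\lambda\sum_{t=\tau}^T\ALG_t\le\frac{1+\lambda}q\,\Phi^\tau_{q,d}(\sigma).
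\]
\end{lemma}
\begin{proof}
The left-hand side is $\sum_{t=\tau}^T\nabla_t$, where $\nabla_t\coloneqq d(\pi_t)-d(\pi_{t-1})+\lambda\,\ALG_t$. By the definition of $\Step$, every $T$-schedule $\pi'$ satisfies
\begin{equation}\label{eq:nabla}
\nabla_T\le(1+\lambda)\,d(\pi'\setminus\pi_{T-1})-(1-\lambda)\,d(\pi_{T-1}\setminus\pi').
\end{equation}
We use induction on $T$. If $T=\tau$, then $\Phi^\tau_{q,d}(\sigma)=q\,d(\sigma)$, and~\eqref{eq:nabla} with $\pi'=\sigma$ suffices.

Let $T>\tau$. Let $f$ be the edge of $\sigma$ at pickup $T$, and let $P$ be its link with $\pi_{T-1}$. Taking $\pi'=\pi_{T-1}\triangle P$ in~\eqref{eq:nabla} gives $\nabla_T\le(1+\lambda)d(f)+z$, where
\[
z=(1+\lambda)\,d(P\cap\sigma|_{T-1})-(1-\lambda)\,d(P\cap\pi_{T-1}).
\]
If $z>0$, then $P\ne\{f\}$, so the source of $f$ is used by $\pi_{T-1}$ and is smaller than $T-1$. In that case $n_\sigma(T-1)\ge2$, and hence $q^{n_\sigma(T-1)}/2\ge q$. Whatever the sign of $z$, Lemma~\ref{lem:exchange} therefore gives a $(T-1)$-schedule $\sigma'$ with
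\[
\Phi^\tau_{q,d}(\sigma)-\Phi^\tau_{q,d}(\sigma')\ge q\,d(f)+q\max\{0,z\}\ge\frac q{1+\lambda}\nabla_T .
\]
Apply the induction hypothesis to $\sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basic}]
Apply Lemma~\ref{lem:basic} with $\tau=1$ and an optimal schedule. Since $\Phi^1_{q,d}(\sigma)\le q^k\,\OPT$ and $d(\pi_T)\ge\OPT$,
\[
\ALG\le\frac{(1+\lambda)q^{k-1}-1}\lambda\,\OPT .
\]
The choice $\lambda=1/(k+1)$ gives $q=2+2/k$ and the stated ratio. Finally, $(k+2)(1+1/k)^{k-1}=\frac{k(k+2)}{k+1}(1+1/k)^k<e(k+1)$.
\end{proof}

\begin{corollary}\label{cor:base}
Property~\ref{prop:main} holds for $\cA_2$ with constant $768$.
\end{corollary}
\begin{proof}
Here $\lambda=1/3$ and $q=3$. Stability gives $d(\pi_t)\le2\,\OPT$ for all $t\le T$, which proves (a). Lemma~\ref{lem:basic} then gives $\sum_{t\ge\tau}\ALG_t\le\frac43\Phi^\tau_{3,d}(\sigma)+6\,\OPT$. Part (b) follows from $d\le256\,d_{\eta_2}$ and $3^n\le\frac94\cdot2^n$ for $n\le2$.
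\end{proof}

\subsection{The Cost of Restarting}\label{sec:restart}

Fix $B$, and abbreviate
\[
\eta=\eta_B,\qquad \eta'=\eta_{2B}=\eta/8,\qquad \ell=d_{\eta'},\qquad E=E_B,\qquad K=K_B .
\]
Throughout this subsection we assume that $\cA_B$ satisfies Property~\ref{prop:main} with a constant $C$ such that
\begin{equation}\label{eq:C}
K\le C\eta\,2^B,
\end{equation}
and we analyze $\cA_{2B}$. Anchors satisfy Claim~\ref{cl:stable} with $\kappa=\frac{1+\eta}{1-\eta}\le2$.

The requests given to one copy of $\cA_B$ form a \emph{phase}. Phase $j$ consists of the requests $t_{j-1}+1,\dots,t_j$, where $t_0=0$. A phase is \emph{complete} if it ends with a restart. Only the last phase can be incomplete, and then it ends at $T$. Let $\hat\pi_{j-1}$ be the anchor at the start of phase $j$, and let $\omega_j$ be the optimal cost of the copy's instance on the whole phase. Let $F(t)$ be the minimum $\ell$-length of a $t$-schedule. This function is nondecreasing and at most $\OPT$.

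We first reduce the analysis to a bound on the sum of the $\omega_j$.

\begin{claim}[Cost of the phases]\label{cl:cost}
Every phase satisfies $\omega_j\le3F(t_j)/\eta'\le24\,\OPT/\eta$, and $d(\pi_T)\le(2+3E)\OPT/\eta'$. If request $\tau$ belongs to phase $j_0$, then
\[
\sum_{t=\tau}^T\ALG_t\le(B+3)E\sum_{j\ge j_0}\omega_j+E\,\OPT .
\]
\end{claim}
\begin{proof}
Stability gives $\ell(\hat\pi_{j-1})\le2F(t_{j-1})$. Let $\sigma$ be a $t_j$-schedule with $\ell(\sigma)=F(t_j)$. Shortcutting it gives $\omega_j\le d(\sigma)+d(\hat\pi_{j-1})\le3F(t_j)/\eta'$. By Property~\ref{prop:main}(a), the copy's schedule has $d$-length at most $E\omega_j$ throughout phase $j$. Together, these bounds give the bound on $d(\pi_T)$.

The requests of phase $j$ that do not cause a restart cost at most $K\omega_j$ in total, by the test in Algorithm~\ref{alg:main}. A restart discards the copy's previous schedule and changes the anchor, so it costs at most $E\omega_j+d(\hat\pi_{j-1}\triangle\hat\pi_j)$. One candidate for $\hat\pi_j$ is $\hat\pi_{j-1}$ extended by an optimal schedule for the phase. Therefore
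\[
\ell(\hat\pi_j)-\ell(\hat\pi_{j-1})+\eta\,\ell(\hat\pi_{j-1}\triangle\hat\pi_j)\le(1+\eta)\omega_j\le2\omega_j .
\]
Summing over the complete phases $j\ge j_0$, and using $\ell(\hat\pi_{j_0-1})\le2\,\OPT$, shows that their anchor changes have total $d$-length at most
\[
\frac2{\eta\eta'}\Bigl(\OPT+\sum_{j\ge j_0}\omega_j\Bigr).
\]
The claim follows because $2/(\eta\eta')\le E$ by~\eqref{eq:E}, and $K+2E=(B+3)E$.
\end{proof}

In a complete phase, the copy has paid more than $K\omega_j$. Its guarantee then forces every schedule to be expensive on that phase.

\begin{claim}[One complete phase]\label{cl:phase}
Let phase $j$ be complete, let $t=t_{j-1}$, and let $\sigma$ be a $t_j$-schedule. Put
\[
i=n_\sigma(t+1),\qquad W=\sum_{vu\in\sigma,\,u>t}2^{n_\sigma(u)}\ell(vu).
\]
Then
\begin{equation}\label{eq:phase1}
\frac{BE}C\,\omega_j\le W+2^i\omega_j .
\end{equation}
If none of the $i$ links $P$ between $\hat\pi_{j-1}$ and $\sigma$ contains an initial source, then also
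\begin{equation}\label{eq:phase2}
\frac{BE}C\,\omega_j\le W+2^i\cdot3i\eta\max_P\ell(P\cap\sigma|_t).
\end{equation}
\end{claim}
\begin{proof}
We keep the original request numbers in the copy's instance. Let $\tilde d$ be the function $d_\eta$ of that instance, which discounts the edges at the free sources of $\hat\pi_{j-1}$. We first show that every schedule $\rho$ for the whole instance satisfies
\begin{equation}\label{eq:local}
BE\,\omega_j\le C\sum_{vu\in\rho}2^{n_\rho(u)}\tilde d(vu).
\end{equation}
Let $\tau'$ be the first request of the phase with $n_\rho(\tau')\le B$. It exists because the last load is $1$. Let $\rho^-$ consist of the edges of $\rho$ with pickups before $\tau'$. The copy was not restarted before $\tau'$, so its cost on those requests is at most $K\,d(\rho^-)\le C2^B\tilde d(\rho^-)$, by~\eqref{eq:C}. We bound its cost from $\tau'$ onwards by Property~\ref{prop:main}(b). In the sum of the two bounds, an edge $vu\in\rho^-$ has coefficient
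\[
C\bigl(2^B+2^{n_\rho(\tau')}\bigr)\le C2^{B+1}\le C2^{n_\rho(u)}.
\]
The copy's total cost is thus at most the right-hand side of~\eqref{eq:local} plus $E\omega_j$. This cost exceeds $K\omega_j=(B+1)E\omega_j$, which proves~\eqref{eq:local}.

For~\eqref{eq:phase1}, let $\sigma^\circ$ consist of the edges of $\sigma$ with sources after $t$. On these edges, $\tilde d=\ell$. The matching $\sigma^\circ$ misses exactly $i$ pickups of the phase. Let $\rho^*$ be an optimal schedule for the phase. Each missed pickup starts an augmenting path in $\sigma^\circ\triangle\rho^*$, and these paths are disjoint. Augmenting along all of them gives a schedule $\rho\subseteq\sigma^\circ\cup\rho^*$ that uses the sources of $\sigma^\circ$ and $i$ others. Hence, for $u>t$,
\[
n_\rho(u)\le i+\bigl|\{v<u\colon\sigma^\circ\text{ uses }v\}\bigr|-(u-t-1)=n_\sigma(u)\le i .
\]
The sum in~\eqref{eq:local} is therefore at most $W+2^i\omega_j$.

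For~\eqref{eq:phase2}, obtain $\rho$ from $\sigma$ by shortcutting. Its loads equal those of $\sigma$. By assumption, $d=\ell$ on every link. If the link $P$ has crossing edge $f$, then by stability the edge replacing $f$ has $\tilde d$-length at most
\[
\eta\,\ell(P)\le\ell(f)+3\eta\,\ell(P\cap\sigma|_t).
\]
Substituting these $i$ bounds into~\eqref{eq:local} proves~\eqref{eq:phase2}.
\end{proof}

Now fix $\tau$, and let $j_0$ be its phase. For $t\ge\tau$, call a $t$-schedule \emph{admissible} if its load at $\tau$ is at most $2B$. Let $L(t)$ be the minimum $\ell$-length of an admissible $t$-schedule. Schedules that use a single taxi are admissible, and restriction preserves admissibility. Hence $L$ is finite and nondecreasing, and $L\ge F$. Put
\[
\lambda\coloneqq1/B^2=32B\eta,\qquad q\coloneqq2/(1-\lambda).
\]
Call a complete phase $j>j_0$ \emph{small} if $\omega_j\le\lambda L(t_{j-1})/2$, and \emph{large} otherwise. The potential pays for the small phases.

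\begin{claim}[Small phases]\label{cl:small}
Every admissible $T$-schedule $\sigma^*$ satisfies
\[
\frac{BE}C\sum_{j\text{ small}}\omega_j\le\Phi^\tau_{q,\ell}(\sigma^*).
\]
\end{claim}
\begin{proof}
Start from $\sigma^*$ and process the small phases from last to first. Restriction does not increase the potential, and the potential is nonnegative. It therefore suffices to show the following for a small phase $j$ with $t=t_{j-1}\ge\tau$: for every admissible $t_j$-schedule $\sigma$, some admissible $t$-schedule has potential smaller by at least $BE\omega_j/C$.

Let $i\le2B$ and $W$ be as in Claim~\ref{cl:phase}. Apply Lemma~\ref{lem:exchange} to a link $P$ between $\hat\pi_{j-1}$ and $\sigma$, chosen below. Since $\lambda\ge2\eta$, we have $(1-\lambda)\kappa\le1$, so stability gives $(1-\lambda)\ell(P\cap\hat\pi_{j-1})\le\ell(S)$. As $q\ge2$ and $n_\sigma(t)\ge i$, the potential decreases by at least
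\[
W+2^i\cdot\frac\lambda2\,\ell(S).
\]
If some link contains an initial source, choose it. Then $\ell(S)=\ell(\sigma|_t)\ge L(t)\ge2\omega_j/\lambda$, and~\eqref{eq:phase1} shows that the decrease suffices. Otherwise, choose the link that maximizes $\ell(S)=\ell(P\cap\sigma|_t)$. Since $3i\eta\le6B\eta\le\lambda/2$, the decrease suffices by~\eqref{eq:phase2}.
\end{proof}

Only few large phases can occur while $L$ and $F$ stay nearly constant, because each of them allows an exchange that saves a taxi.

\begin{claim}[Large phases]\label{cl:large}
$\displaystyle\sum_{j\text{ large}}\omega_j\le\Bigl(\frac{24}\eta+\frac{108}{\eta^4}\Bigr)\OPT$.
\end{claim}
\begin{proof}
Let $h=L+F$, so that $2F\le h\le2L$. Consider any $2B+2$ large phases $j(0)<\dots<j(2B+1)$, and put $a=t_{j(0)}$, $b=t_{j(2B+1)}$ and $H=h(a)$. We first prove that
\begin{equation}\label{eq:growth}
h(b)>(1+\eta)H .
\end{equation}
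Suppose not. Then each of $L$ and $F$ increases by at most $\eta H$ between $a$ and $b$. Define the \emph{recent length} of a schedule as the $\ell$-length of its edges with pickups after $a$. An admissible $b$-schedule of length $L(b)$ has recent length at most $L(b)-L(a)\le\eta H$. By stability, an anchor computed at a time in $[a,b]$ has recent length at most
\[
\kappa F(b)-F(a)\le\eta H+\frac{2\eta}{1-\eta}\cdot\frac{(1+\eta)H}2\le3\eta H .
\]

For $m=2B+1,\dots,1$, we construct a $t_{j(m)}$-schedule $\sigma^{(m)}$ with load at most $m-1$ at $a+1$ and recent length at most $3\eta H(2B+2-m)$. For $m=1$ this is a contradiction, since loads are positive. The admissible $b$-schedule above serves as $\sigma^{(2B+1)}$.

Given $\sigma^{(m)}$ with $m\ge2$, consider its links with the anchor $\hat\pi_{j(m)-1}$. Suppose that none of them contains a source $v\le a$. Then their edges are not initial and have pickups after $a$. Shortcutting bounds $\omega_{j(m)}$ by the sum of the two recent lengths, so
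\[
\omega_{j(m)}\le3\eta H(2B+1)\le8B\eta H\le16B\eta L(a)=\lambda L(a)/2 .
\]
This is impossible for a large phase that starts after $a$. Hence some link contains a source $v\le a$. Exchange along it with $p=a+1$, and restrict the result to $t_{j(m-1)}$. By~\eqref{eq:drop}, the load at $a+1$ drops by at least one. All new edges come from the anchor, so the recent length grows by at most $3\eta H$. This gives $\sigma^{(m-1)}$ and proves~\eqref{eq:growth}.

We may assume that a large phase exists; let $j$ be the last one. Claim~\ref{cl:cost} gives $\omega_j\le3\,\OPT/\eta'=24\,\OPT/\eta$. Since the phase is large,
\[
h(t_{j-1})\le2L(t_{j-1})\le\frac{4\omega_j}\lambda\le M\coloneqq\frac{12\,\OPT}{\lambda\eta'} .
\]
The values of $h$ at the ends of the other large phases are thus at most $M$. By~\eqref{eq:growth}, going backwards, they shrink by a factor of at least $1+\eta$ with every $2B+1$ large phases. Their sum is at most $(2B+1)M(1+\eta)/\eta\le3BM/\eta$. Claim~\ref{cl:cost} and $F\le h/2$ now bound the contribution of these phases by
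\[
\frac3{2\eta'}\cdot\frac{3BM}\eta=\frac{54B^3}{\eta\,(\eta')^2}\,\OPT=\frac{108}{\eta^4}\,\OPT .\qedhere
\]
\end{proof}

\subsection{Choosing the Constant}

\begin{lemma}\label{lem:double}
If Property~\ref{prop:main} holds for $\cA_B$ with a constant $C$ satisfying~\eqref{eq:C}, then it holds for $\cA_{2B}$ with constant $e^{6/B}C$.
\end{lemma}
\begin{proof}
We use the notation of Section~\ref{sec:restart}, and note that $1/\eta\ge\max\{256,B+3\}$. Part (a) follows from Claim~\ref{cl:cost}, since $(2+3E)/\eta'\le40E/\eta\le E_{2B}$.

For (b), let $\sigma^*$ be an admissible $T$-schedule. Among the phases $j\ge j_0$, only phase $j_0$ and an incomplete last phase are neither small nor large. Each of these has $\omega_j\le24\,\OPT/\eta$. With Claims~\ref{cl:small} and~\ref{cl:large}, and since $72/\eta\le1/\eta^4$, this gives
\[
\sum_{j\ge j_0}\omega_j\le\frac C{BE}\,\Phi^\tau_{q,\ell}(\sigma^*)+\frac{109}{\eta^4}\,\OPT .
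\]
Claim~\ref{cl:cost} then yields
\[
\sum_{t=\tau}^T\ALG_t\le\Bigl(1+\frac3B\Bigr)C\,\Phi^\tau_{q,\ell}(\sigma^*)+\Bigl(\frac{109(B+3)}{\eta^4}+1\Bigr)E\,\OPT .
\]
The coefficient of $\OPT$ is at most $E/\eta^6=E_{2B}$. All exponents in the potential are at most $2B$, and $\lambda=1/B^2\le1/4$, so
\[
\Phi^\tau_{q,\ell}(\sigma^*)\le(1-\lambda)^{-2B}\,\Phi^\tau_{2,\ell}(\sigma^*)\le e^{3/B}\,\Phi^\tau_{2,\ell}(\sigma^*).
\]
Since $\ell=d_{\eta_{2B}}$ and $1+3/B\le e^{3/B}$, part (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let
\[
C_0\coloneqq\max\Bigl\{768,\ \sup_{B\in\{2,4,8,\dots\}}\frac{K_B}{\eta_B2^B}\Bigr\},
\]
which is finite by~\eqref{eq:E}. Every $C\ge C_0$ satisfies~\eqref{eq:C} for every $B$. By Corollary~\ref{cor:base}, Property~\ref{prop:main} holds for $\cA_2$ with constant $C_0$. Applying Lemma~\ref{lem:double} repeatedly shows that it holds for every $\cA_B$ with constant
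\[
C_0\exp\Bigl(\frac62+\frac64+\frac68+\cdots\Bigr)=e^6C_0 .
\]
Lemma~\ref{lem:implication} completes the proof.
\end{proof}

\end{document}
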